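\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Ends and complete convergence for contact processes]{Ends and complete convergence for contact processes on non-amenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82C22, 60J80.}
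\keywords{Contact process, trace, topological ends, local survival, complete convergence.}

\begin{abstract}
We show that on any non-amenable unimodular transitive graph, the trace of a surviving contact process has infinitely many ends at every infection rate up to and including the threshold for local survival. We then prove that the complete convergence theorem holds above this threshold. In particular, local survival implies complete convergence on every non-amenable transitive graph.
\end{abstract}

\maketitle

\section{Introduction}
The contact process is the following model for the spread of an infection. Let $G$ be an infinite, connected, locally finite graph with vertex set $V$, and fix $\lambda>0$. Each vertex is either healthy or infected. An infected vertex recovers at rate $1$, and infects each of its neighbours at rate $\lambda$. One may think of a branching random walk in which particles at the same vertex merge.

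We write $\xi^A_t$ for the infected set at time $t$ when the process starts from $A$, and $\sigma(A)$ for the probability that it \emph{survives}, meaning that it never becomes empty. Throughout the paper $G$ is vertex-transitive, $d$ is its degree, and $o$ is a fixed vertex. The \emph{trace} is the subgraph induced by the vertices that are ever infected in the process started from $o$.

We say that the process \emph{survives locally} if, with positive probability, $o\in\xi^o_t$ at arbitrarily large times. Let $\lambda_1\le\lambda_2$ be the critical rates for survival and for local survival; both are positive and finite. Let $\nu$ be the limit of the law of $\xi^V_t$. \emph{Complete convergence} is the statement that, for every $A\subseteq V$, the law of $\xi^A_t$ converges weakly to $\sigma(A)\nu+(1-\sigma(A))\delta_\emptyset$.

For branching random walk, the threshold for local survival is given by the spectral radius of the walk \citep{BP}, and there is no local survival at the threshold \citep{GM,BZ}. \citet{CR} studied the ends of the trace at this critical point. They gave a sufficient condition for there to be infinitely many, and recorded Benjamini's conjecture that this is so on all non-amenable transitive graphs. \citet{H20} proved the conjecture for unimodular graphs, a class that contains all Cayley graphs.

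For the contact process, the second threshold has been understood mainly on lattices and trees. Complete convergence on $\Z^n$ follows from the work of \citet{BG}. On regular trees of degree at least three, $\lambda_1<\lambda_2$ \citep{Pem,Lig96,Sta}. There \citet{Zha} proved that there is no local survival at $\lambda_2$ and that complete convergence holds above it; see also \citet{SS98}. The boundary of the trace on a tree was studied by \citet{LS}.

On general transitive graphs there are results about the first threshold \citep{AJ,Swa}, and $\lambda_1<\lambda_2$ holds when the isoperimetric constant is large enough \citep{Sch}. \citet{SS97} showed that complete convergence behaves erratically on general graphs of bounded degree. They also showed that on a transitive graph, local survival leaves room for only two extremal invariant measures, which falls short of convergence to them. See \citet{Lyo} and \citet{Lig99} for surveys.

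Here we ask the question of Candellero and Roberts for the contact process. There is no formula for $\lambda_2$, descendants of different particles interact, and the graph need not have the cut vertices on which arguments for trees rely. Nevertheless the answer is the same as for branching random walk.

\begin{theorem}\label{ends}
Suppose that $G$ is non-amenable and unimodular, and that $\lambda\le\lambda_2$. Then, almost surely on the event of survival, the trace has infinitely many ends.
\end{theorem}

The main case is $\lambda=\lambda_2$. When $\lambda>\lambda_2$ the trace of a surviving process is the whole graph, and our second theorem says that much more is true.

\begin{theorem}\label{cc}
On any transitive graph, complete convergence holds for every $\lambda>\lambda_2$. If $G$ is non-amenable, then there is no local survival at $\lambda_2$, and so local survival implies complete convergence.
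\end{theorem}

Thus Zhang's theorem extends from trees to all non-amenable transitive graphs. We know of no earlier proof of either theorem on a one-ended non-amenable graph, such as the product of a tree with $\Z$. We do not address whether $\lambda_1<\lambda_2$, and we do not assume it.

In Section \ref{below} we show that for $\lambda<\lambda_2$ the matrix of infection probabilities decays exponentially as an operator on $\ell^2(V)$. This takes the place of the formula for the threshold. In Section \ref{purple} we show that if two independent traces had infinite intersection at $\lambda_2$, then the same would happen slightly below $\lambda_2$; this leads to Theorem \ref{ends}. Section \ref{above} proves Theorem \ref{cc} by a renormalisation in which distances are measured by the process itself.

\section{Preliminaries}\label{prelim}

\subsection{The graphical representation}
Our theorems are unaffected by a linear change of time. From now on we write $\lambda=e^{2\beta}$ and $\lambda_2=e^{2\beta_*}$, and take the infection rate to be $e^\beta$ and the recovery rate to be $e^{-\beta}$. We show $\beta$ in the notation only when it is needed.

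Place Poisson \emph{marks} at rate $e^{-\beta}$ on each line $\{x\}\times\R$, and Poisson \emph{arrows} at rate $e^\beta$ along each directed edge. Call the configuration $\omega$, and let $\theta_s$ be the shift by time $s$. An \emph{open path} moves forward in time, avoids the marks, and may jump along arrows. We write $a\to b$ if an open path leads from $a$ to $b$, so that $\xi^A_t=\{y:A\times\{0\}\to(y,t)\}$. Primes on $\omega$ and $\xi$ denote independent copies. For each $x$ we fix an automorphism $\phi_x$ with $\phi_x(o)=x$, taking $\phi_o$ to be the identity. The ball of radius $r$ about $x$ is $B(x,r)$.

Put $p_t(A,B)=\P(\xi^A_t\cap B\ne\emptyset)$, and regard $p_t=(p_t(x,y))_{x,y\in V}$ as a matrix. Inequalities between matrices are entrywise. Time reversal and the Markov property give
\begin{gather}
p_t(A,B)=p_t(B,A),\qquad \P(\xi^A_s\cap\xi'^{B}_t\ne\emptyset)=p_{s+t}(A,B),\label{dual}\\
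p_s(x,y)p_t(y,z)\le p_{s+t}(x,z)\le (p_sp_t)(x,z).\label{mult}
\end{gather}
The process is increasing in $\beta$. Multiplying both rates by $s/t$, we also see that
\begin{equation}\label{speed}
p^{\beta-h}_t(A,B)\le p^\beta_s(A,B)\le p^{\beta+h}_t(A,B)\qquad\text{if }|\log(s/t)|\le h.
\end{equation}
Ignoring the marks gives
\begin{equation}\label{jumps}
\E\,\#\{\text{open paths from $(x,0)$ to time $t$ with $n$ jumps}\}\le (de^\beta t)^n/n!.
\end{equation}
In the monotone coupling, a finite path that is open at $\beta$ is almost surely open at slightly smaller parameters. So the probability of an event that is witnessed by finitely many finite open paths is left-continuous in $\beta$.

The measure $\nu$ is the law of $\eta=\{x:\xi^x\text{ survives}\}$. Suppose that $\sigma:=\sigma(\{o\})>0$. The event $\{x\in\eta\}$ can be approximated by events that depend on a bounded region, so its covariance with $\{y\in\eta\}$ tends to zero with the distance between $x$ and $y$. Hence for each $N$, if $S$ is a non-empty set of at most $N$ points that are sufficiently far apart, then
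\begin{equation}\label{var}
\Var|\eta\cap S|\le|S|\qquad\text{and}\qquad 1-\sigma(S)\le\frac1{\sigma^2|S|}.
\end{equation}
In particular, every infinite set has finite subsets whose survival probability is arbitrarily close to $1$.

\subsection{Ends and repeated visits}
A connected, locally finite graph has infinitely many ends if, for each $k$, the removal of some finite set of vertices leaves at least $k$ infinite components. To find such sets in the trace we will need to know which parts of $G$ the infection keeps visiting. We start with a standard lemma.

\begin{lemma}\label{cover}
Let $A$ be finite, $W\subseteq V$ and $r\ge0$.
\begin{enumerate}
\item[(a)] Almost surely, if $\xi^A$ meets $W$ at arbitrarily large times, then it does so for an infinite total time, and at arbitrarily large times it contains a ball $B(x,r)$ with $x\in W$.
\item[(b)] If there is local survival then, almost surely on survival, every finite set is contained in $\xi^A_t$ at arbitrarily large times.
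\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $x\in W$ is infected at a stopping time. With conditional probability at least some $c(r)>0$, it stays infected for one unit of time, at the end of which all of $B(x,r)$ is infected. Part (a) follows from the conditional Borel--Cantelli lemma. By (a) and transitivity, the event in (b) has probability bounded below over all non-empty initial sets. L\'evy's zero-one law now gives (b).
\end{proof}

We will also use the argument for (a) with several independent processes running side by side.

\subsection{The spectral radius and unimodularity}
Let $P$ be the transition matrix of simple random walk on $G$, and $\rho=\|P\|$ its spectral radius. All operator norms are on $\ell^2(V)$. The graph is \emph{non-amenable} if $\rho<1$. By Cauchy--Schwarz,
\begin{equation}\label{growth}
|B(o,n)|\ge 1/P^{2n}(o,o)\ge\rho^{-2n}.
\end{equation}
The graph is \emph{unimodular} if $\sum_z F(o,z)=\sum_xF(x,o)$ for every $F:V^2\to[0,\infty]$ that is invariant under automorphisms; see \citet[Chapter 8]{LP}.

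The next lemma is the only place where unimodularity is used. It is an instance of the well-known spectral gap for factors of independent variables on non-amenable graphs (see for example \citealp{LN}).

\begin{lemma}\label{gap}
Suppose that $G$ is unimodular. Fix $t$, and let $a_n=p_t(B(o,n),B(o,n))$. Then $a_{n+1}\ge a_n+(1-\rho)a_n(1-a_n)$.
\end{lemma}

\begin{proof}
Let $F_x$ be the indicator that $B(x,n)\times\{0\}\to B(x,n)\times\{t\}$. If $x$ and $y$ are neighbours then $\E\max(F_x,F_y)\le a_{n+1}$, so $\E(F_x-F_y)^2\le2(a_{n+1}-a_n)$.

Attach to each vertex its marks and outgoing arrows. These are independent for different vertices, so there is an orthogonal (Hoeffding) decomposition $F_x=\sum_SF_{x,S}$ indexed by the finite sets $S\subset V$. Define the invariant function
\[f(x,z)=\Big(\sum_{S\ni z}\frac{\E F_{x,S}^2}{|S|}\Big)^{1/2}.\]
Then $\sum_zf(x,z)^2=a_n(1-a_n)$, and by the triangle inequality
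\[\sum_z(f(x,z)-f(y,z))^2\le\E(F_x-F_y)^2.\]
Put $\psi(x)=f(x,o)$. Unimodularity gives $\|\psi\|^2=a_n(1-a_n)$ and
\[2d\langle\psi,(I-P)\psi\rangle=\sum_x\sum_{y\sim x}(\psi(x)-\psi(y))^2=\sum_z\sum_{y\sim o}(f(o,z)-f(y,z))^2.\]
The left side is at least $2d(1-\rho)\|\psi\|^2$, and the right side is at most $2d(a_{n+1}-a_n)$.
\end{proof}

\section{Bottlenecks and the process without local survival}\label{below}

Our first aim is to turn a qualitative statement about one vertex into a bound on an operator norm.

\begin{proposition}\label{norm}
If $p^\beta_t(o,o)\to0$ as $t\to\infty$, then $\|p^\gamma_t\|$ decays exponentially in $t$ for every $\gamma<\beta$.
\end{proposition}

We first draw the consequences that we need. Let $R^A=\bigcup_t\xi^A_t$.

\begin{corollary}\label{three}
\begin{enumerate}
\item[(a)] If $\beta<\beta_*$ and $A$ is finite, then $\sum_x\P(x\in R^A)^2<\infty$.
\item[(b)] If $\beta>\beta_*$, then $\limsup_{t\to\infty}p_t(o,o)>0$.
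\item[(c)] If $G$ is non-amenable, then there is no local survival at $\beta_*$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof (assuming Proposition \ref{norm})]
Without local survival we have $p_t(o,o)\to0$. So for $\beta<\beta_*$ the matrix $g=\int_0^\infty p_t\,dt$ is bounded on $\ell^2(V)$. An infection lasts for mean time $e^\beta$, so $\P(x\in R^A)\le e^{-\beta}\sum_{y\in A}g(y,x)$, and (a) follows.

If (b) failed, then the expected time spent at $o$ would be finite at some parameter above $\beta_*$. This contradicts Lemma \ref{cover}(a).

For (c) we use the argument of \citet{H16}. Let $\kappa_\beta(n)$ be the minimum of $\P_\beta(x\in R^o)$ over $x\in B(o,n)$. By the strong Markov property, $\kappa_\beta(mn)\ge\kappa_\beta(n)^m$. For $\beta<\beta_*$, part (a) and \eqref{growth} give $\kappa_\beta(mn)\le C_\beta\rho^{mn}$. Letting $m\to\infty$ shows that $\kappa_\beta(n)\le\rho^n$, and by left-continuity this also holds at $\beta_*$. Under local survival, Lemma \ref{cover}(b) would give $\kappa_{\beta_*}(n)\ge\sigma>0$ for all $n$.
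\end{proof}

The proof of Proposition \ref{norm} uses two inequalities, which we prove in Section \ref{appendix}. Let $k$ be a positive integer. A \emph{$k$-chain at $\beta$} between space-time points $a$ and $b$ is a sequence of at most $k$ pairs $(u_0,v_0),\dots,(u_n,v_n)$ such that
\begin{itemize}
\item $u_0=a$, $v_n=b$, and $\P_\beta(u_i\to v_i)\ge1/(2k^2)$ for every $i$;
\item $v_{i-1}$ and $u_i$ have the same time coordinate, and equal or adjacent vertices.
\end{itemize}

\begin{lemma}[Bottlenecks]\label{bottle}
If there is no $k$-chain at $\beta$ from $a$ to $b$, then for every $h>0$,
\[\P_{\beta-h}(a\to b)\le e^{-hk/2}\,\P_\beta(a\to b).\]
\end{lemma}

Next, for real $n\ge0$, let $q_{t,n}(x,y)$ be the probability that an open path with at most $n$ jumps leads from $(x,0)$ to $(y,t)$. This is a symmetric matrix. Put
\[M(T)=\sup\{(p_sp_t)(x,y):s+t\le T,\ x,y\in V\},\]
which is finite by \eqref{jumps}. The following lemma reverses the second inequality in \eqref{mult}, at a price.

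\begin{lemma}[Detours]\label{detour}
If $T=s+t$, then
\[q_{s,m}\,q_{t,n}\le\big(1+(m+n+de^\beta T)^2M(T)\big)\,q_{T,m+n}.\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{norm}]
We first show that for each $\gamma<\beta$ there is a constant $C$ such that
\begin{equation}\label{poly}
p^\gamma_t\le Ct^{-3}p^\beta_t\qquad\text{for all }t\ge1.
\end{equation}
Let $m_\beta(t)=\sup\{p^\beta_s(x,y):s\ge t,\ x,y\in V\}$. This tends to zero, since $p_s(x,y)^2\le p_{2s}(o,o)$. If $m_\beta(t)<1/(2k^2)$, then every $k$-chain at $\beta$ lasts for time less than $kt$, so Lemma \ref{bottle} applies to all connections of duration at least $kt$.

Take $J$ large, set $\beta_J=\beta$, and choose $t_J\ge1$ with $m_\beta(t_J)<16^{-J}/2$. For $j\ge J$ set $\beta_{j+1}=\beta_j-2^{-j}$ and $t_{j+1}=4^jt_j$. If $m_{\beta_j}(t_j)<16^{-j}/2$, then the lemma with $k=4^j$ gives
\[p^{\beta_{j+1}}_s\le\exp(-2^{j-1})\,p^\beta_s\qquad\text{for all }s\ge t_{j+1}.\]
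In particular $m_{\beta_{j+1}}(t_{j+1})<16^{-j-1}/2$, so the display holds for all $j\ge J$. For large $J$ every $\beta_j$ exceeds $\gamma$. Since $\log t_j=O(j^2)$, we obtain \eqref{poly}.

Now work at $\gamma$. Put $L=de^\gamma$ and $q_t=q_{t,eLt}$. By \eqref{jumps}, every row and column sum of $p_t-q_t$ is at most
\[\sum_{n>eLt}\frac{(Lt)^n}{n!}\le e^{-eLt}\sum_{n\ge0}\frac{(eLt)^n}{n!}=1.\]
Hence, by Lemma \ref{detour}, if $T=s+t$ then
\[(p_sp_t)(x,y)\le2+(q_sq_t)(x,y)\le2+m_\gamma(T)\big(1+16L^2T^2M(T)\big).\]
By \eqref{poly} this is at most $3+M(T)/2$ once $T$ exceeds some $T_0$. Therefore $M(T)\le\max\{M(T_0),6\}$ for all $T$.

Since $M$ is bounded, Lemma \ref{detour} gives a constant $C_1\ge1$ with $q_t^2\le C_1t^2q_{2t}$ for $t\ge1$. The matrices $\tilde q_t=q_t/(4C_1t^2)$ then satisfy $\tilde q_t^{\,2}\le\tilde q_{2t}$. Iterating, every entry of $\tilde q_t^{\,2^j}$ is at most $1$, for every $j$. As $\tilde q_t$ is bounded and self-adjoint, the spectral theorem gives $\|\tilde q_t\|\le1$. Thus $\|p^\gamma_t\|\le1+4C_1t^2$.

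Finally let $\gamma'<\gamma$. Applying \eqref{poly} to this pair of parameters shows that $\|p^{\gamma'}_t\|=O(1/t)$. The norm is submultiplicative by \eqref{mult}, so it decays exponentially. Since $\gamma'<\gamma<\beta$ were arbitrary, the proof is complete.
\end{proof}

\section{Collisions, purple vertices, and a proof of Theorem \ref{ends}}\label{purple}

In this section $G$ is non-amenable and unimodular, and $\beta\le\beta_*$. By Corollary \ref{three}(c) there is no local survival. So, almost surely, a process meets a set at arbitrarily large times if and only if it visits infinitely many of its vertices.

We borrow the colours of \citet{CR}. Run a \emph{red} process $\xi$ and an independent \emph{blue} process $\xi'$ from finite sets, and let $R$ and $R'$ be the sets of vertices that they ever infect. The vertices of $R\cap R'$ are \emph{purple}. We say that the processes \emph{collide} at time $t$ if $\xi_t\cap\xi'_t\ne\emptyset$. Note that a vertex can become purple without any collision.

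\begin{proposition}\label{finitepurple}
Almost surely there are only finitely many purple vertices.
\end{proposition}

\begin{lemma}\label{apart}
Suppose that $\sigma>0$. For all $N$, $n$ and $\varepsilon>0$ there are vertices $x_1,\dots,x_N$ such that, with probability at least $1-\varepsilon$, no two of $N$ independent processes started from $B(x_1,n),\dots,B(x_N,n)$ ever collide.
\end{lemma}

These two statements are enough for our first theorem.

\begin{proof}[Proof of Theorem \ref{ends} (assuming Proposition \ref{finitepurple} and Lemma \ref{apart})]
We may suppose that $\sigma>0$. Fix $k$ and $\varepsilon\in(0,1)$. Choose $N$ so that, with probability at least $1-\varepsilon$, at least $k$ of $N$ independent processes started from single vertices survive. Take $x_1,\dots,x_N$ from Lemma \ref{apart} with $n=0$. By Lemma \ref{cover}(a) with $W=V$, on survival there is a finite stopping time $\tau$ at which $\xi^o$ contains $\phi_x(x_1),\dots,\phi_x(x_N)$ for some $x$. List the infected vertices at time $\tau$ as $y_1,\dots,y_m$, with these $N$ first.

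We construct the future from independent graphical representations $\omega^1,\dots,\omega^m$. Give $y_i$ the label $i$. A vertex with label $i$ obeys the marks and outgoing arrows of $\omega^i$, and each such arrow passes the label $i$ to its target unless the target currently has a smaller label. The labelled vertices form a contact process. Those with label $i$ are contained in the process $\zeta^i$ started from $y_i$ and driven by $\omega^i$. If $\zeta^1,\dots,\zeta^N$ never collide, then this containment is an equality for all $i\le N$.

Let $R_i$ be the set of vertices that ever carry the label $i$. With conditional probability at least $1-2\varepsilon$, at least $k$ of these sets are infinite. For $i\ne j$, only finitely many vertices of $R_i$ lie within distance $1$ of $R_j$. Indeed, otherwise Lemma \ref{cover}(a), applied to $\zeta^i$ given $\zeta^j$ with $r=1$, would contradict Proposition \ref{finitepurple}.

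Remove all these vertices from the trace, together with those infected by time $\tau$. What remains has finitely many components, and each lies within a single $R_i$ and meets no other. So each infinite $R_i$ contains its own infinite component. As $k$ and $\varepsilon$ were arbitrary, the theorem follows.
\end{proof}

We deal with collisions first. This is where the spectral gap enters.

\begin{lemma}\label{collide}
Almost surely the red and blue processes do not collide after some finite time.
\end{lemma}

\begin{proof}
Suppose that they collide at arbitrarily large times with positive probability. On this event, by the argument for Lemma \ref{cover}(a), they collide for an infinite total time, and for every $n$ there is a time at which $\xi_t\cap\xi'_t$ contains a ball of radius $n$.

Put $g_T(A,B)=\int_0^Tp_t(A,B)\,dt$. For finite $A$ and $B$ we have $p_t(A,B)\le C(A,B)\,p_{t+2}(o,o)$. So \eqref{dual} and the infinite collision time show that $g_T(o,o)\to\infty$. We can therefore choose a sequence of values of $T$ tending to infinity along which
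\[Q(A,B)=\lim\frac{g_T(A,B)}{g_T(o,o)}\]
exists and is finite for all finite $A$ and $B$. The function $Q$ is increasing and invariant under automorphisms. Also
\[\E\,g_T(\xi^A_s,\xi'^B_s)=\int_{2s}^{T+2s}p_t(A,B)\,dt\le g_T(A,B)+2s,\]
so by Fatou's lemma $Q(\xi_t,\xi'_t)$ is a non-negative supermartingale. Its paths are almost surely bounded. By the first paragraph, the deterministic sequence $Q_n=Q(B(o,n),B(o,n))$ must then be bounded.

On the other hand, $p_t(B(o,n),B(o,n))\to0$ as $t\to\infty$, because there is no local survival. Integrating Lemma \ref{gap} over $t\le T$ and dividing by $g_T(o,o)$, we find that $Q_{n+1}\ge(2-\rho)Q_n$. Since $Q_0=1$ and $\rho<1$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{apart}]
Let $f(A_1,\dots,A_N)$ be the probability that some two of $N$ independent processes started from these sets ever collide. Run independent processes $\zeta^1,\dots,\zeta^N$ from $o$. Then $f(\zeta^1_t,\dots,\zeta^N_t)$ is the conditional probability of a collision at or after time $t$. It is a supermartingale, and its mean tends to zero by Lemma \ref{collide}, so it tends to zero almost surely. With positive probability all $N$ processes survive. In that case there are arbitrarily large times at which each of them contains a ball of radius $n$. Since $f$ is increasing, the result follows.
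\end{proof}

We now turn to purple vertices. For $\beta<\beta_*$ their expected number is finite by Corollary \ref{three}(a). We cannot hope for this at $\beta_*$, since it already fails for critical branching random walk on a tree. Instead we restart the processes at a purple vertex. The two colours arrive there at different times, and neither can tell on arrival that the vertex will be purple, so we restart them one at a time.

\begin{proof}[Proof of Proposition \ref{finitepurple}]
Suppose that $|R\cap R'|=\infty$ with positive probability at $\beta_*$. By L\'evy's zero-one law and monotonicity, there is an $n$ such that this probability exceeds $9/10$ when both processes start from $B(o,n)$. We use these initial sets from now on.

Take $x_1,\dots,x_4$ from Lemma \ref{apart} at $\beta_*$ with $\varepsilon=1/2500$, and choose $r$ so that $B(o,r)$ contains the four balls $B(x_i,n)$. Let
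\[T_x=\inf\{t\ge1:\xi_t\supseteq B(x,r)\},\qquad C=\{x:T_x<\infty\},\]
and define $T'_x$ and $C'$ in the same way from the blue process. Apply Lemma \ref{cover}(a) to red given blue, and then to blue given red. We find that, almost surely, if $R\cap R'$ is infinite then so is $C\cap R'$, and hence so is $C\cap C'$. By left-continuity we can fix $\beta<\beta_*$ such that
\begin{equation}\label{meet}
\P_\beta(C\cap C'\ne\emptyset)\ge9/10.
\end{equation}
The rest of the proof takes place at this $\beta$.

Let $D_k$ be the event that $\xi_t\cap R'\ne\emptyset$ for some $t\ge k$. We claim that $\P(D_k)\ge4/5$ for every $k$. This implies that there are infinitely many purple vertices with probability at least $4/5$, contrary to Corollary \ref{three}(a).

The claim is trivial for $k=0$, so suppose that it holds for some $k$. Let $U_x$ be the set of pairs $(\omega,\omega')$ such that, for some $i\le4$, the red and blue processes started from $\phi_x(B(x_i,n))$ satisfy $D_k$. Four processes driven by one graphical representation evolve as independent processes until two of them collide. Collisions are no more likely at $\beta$ than at $\beta_*$, so
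\[\P((\omega,\omega')\notin U_x)\le 5^{-4}+2\varepsilon\le1/400.\]
Let $h_x(\omega')$ be the conditional probability of this event given $\omega'$. By Markov's inequality, $\P(h_x(\omega')>1/20)\le1/20$. Call $x$ \emph{good} if $x\in C'$ and $h_x(\theta_{T'_x}\omega')\le1/20$. The set of good vertices depends only on $\omega'$.

First condition on $\omega$, which fixes $C$. Stop the blue process at time $\min_{x\in C}T'_x$, breaking ties by a fixed ordering of $V$. If this time is finite then, by the strong Markov property, the minimising vertex is good with probability at least $19/20$. So by \eqref{meet}, $C$ contains a good vertex with probability at least $17/20$.

Now condition on $\omega'$ instead, which fixes the good vertices and the times $T'_x$. Stop the red process at the minimum of $T_x$ over good $x$. If this time is finite then, with probability at least $19/20$, the minimising vertex satisfies $(\theta_{T_x}\omega,\theta_{T'_x}\omega')\in U_x$. Since $T_x\ge1$, this implies $D_{k+1}$. Thus $\P(D_{k+1})\ge17/20-1/20=4/5$, as claimed.
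\end{proof}

\section{Cells, a zero-one law, and a proof of Theorem \ref{cc}}\label{above}

We return to an arbitrary transitive graph. Above $\beta_*$, Corollary \ref{three}(b) gives a sequence of times at which $o$ has a fair chance of being infected. We must improve the chance, and we must fill the gaps in the sequence.

\begin{proposition}\label{zeroone}
Suppose that $t_j\to\infty$ and $\inf_jp^\alpha_{t_j}(o,o)>0$. Let $A$ be finite, and let $\cA$ be an increasing family of subsets of $V$ that depends on finitely many vertices. Then for every $\beta>\alpha$,
\[\liminf_{j\to\infty}\P_\beta(\xi^A_{t_j}\in\cA)\ge\sigma_\alpha(A)\,\nu_\alpha(\cA).\]
\end{proposition}

\begin{proposition}\label{alltimes}
If $\beta>\beta_*$, then $\liminf_{t\to\infty}p_t(o,o)>0$.
\end{proposition}

The theorem follows by the usual restart argument.

\begin{proof}[Proof of Theorem \ref{cc} (assuming Propositions \ref{zeroone} and \ref{alltimes})]
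The statement about $\lambda_2$ is Corollary \ref{three}(c). Let $\beta_*<\alpha<\beta$ and $D=B(o,n)$. The two propositions give $\liminf_tp^\beta_t(D,D)\ge\sigma_\alpha(D)^2$, which tends to $1$ with $n$.

Work at $\beta$. For finite $A$, let $\tau_A$ be the first time that $\xi^A$ contains $D$. By Lemma \ref{cover}(b), $\P(\tau_A<\infty)\ge\sigma(A)$. Using the strong Markov property, then \eqref{dual}, and then the strong Markov property again,
\[p_t(A,B)\ge\P(\tau_A\le L)\,\P(\tau_B\le L)\inf_{s\ge t-2L}p_s(D,D).\]
Letting $t$, $L$ and $n$ tend to infinity in turn gives $\liminf_tp_t(A,B)\ge\sigma(A)\sigma(B)$ for finite $A$ and $B$. This extends to infinite $A$ by \eqref{var}. Conversely, \eqref{dual} gives $p_t(A,B)\le\P(\xi^A_{t/2}\ne\emptyset)\P(\xi^B_{t/2}\ne\emptyset)$. So $p_t(A,B)\to\sigma(A)\sigma(B)$ for all $A$ and all finite $B$, which is complete convergence.
\end{proof}

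\subsection{The zero-one law}
We use the following consequence of Bourgain's sharp threshold theorem, which we derive in Section \ref{appendix}. A \emph{slab} is a set $V\times(i,i+1)$ with $i\in\Z$.

\begin{lemma}\label{boost}
Given $K,v>0$ and a compact interval $I$, there are $k$ and $\varepsilon\in(0,1)$ with the following property. Let $A\subseteq\Lambda$ be finite, let $t$ be a positive integer, and let $E$ be the event that $A\times\{0\}\to A\times\{t\}$ by a path inside $\Lambda$. Suppose that at some $\gamma\in I$ we have $\Var_\gamma\ind_E\ge v$ and $\frac{d}{d\gamma}\P_\gamma(E)\le K$. Then some event $U$, determined by at most $k$ slabs, satisfies $|\Cov_\gamma(\ind_E,\ind_U)|\ge\varepsilon$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{zeroone}]
The hypothesis implies local survival at $\alpha$. It is enough to show that every subsequence has a further subsequence along which the conclusion holds. By Helly's selection theorem we may therefore assume that
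\[F_\gamma(A,B)=\lim_jp^\gamma_{t_j}(A,B)\]
exists for all $\gamma\in[\alpha,\beta]$ and all finite $A,B$. Call $\gamma\in(\alpha,\beta)$ \emph{regular} if all these monotone functions are continuous at $\gamma$. Only countably many values are not regular. By \eqref{speed}, at a regular value the limit is unchanged if we alter the $t_j$ by bounded amounts. In particular we may take the $t_j$ to be integers.

For regular $\gamma$, the Markov property now shows that $F_\gamma(\xi^A_s,B)$ is a bounded martingale in $s$. Its limit is $0$ on extinction, and by Lemma \ref{cover}(b) it is $\sup_{A'}F_\gamma(A',B)$ on survival. Since $F_\gamma$ is symmetric, it follows that
\[F_\gamma(A,B)=c_\gamma\,\sigma_\gamma(A)\sigma_\gamma(B),\qquad\text{where }c_\gamma=\sup_{A',B'}F_\gamma(A',B').\]
(This step parallels the description of the invariant measures in \citealp{SS97}.) The number $c_\gamma$ increases with $\gamma$, and is at least $c:=F_\alpha(o,o)>0$. If $c_\gamma=1$, then the law of $\xi^A_{t_j}$ at $\gamma$ converges to $\sigma_\gamma(A)\nu_\gamma+(1-\sigma_\gamma(A))\delta_\emptyset$, and the proposition follows by monotonicity.

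Suppose instead that $c_{\gamma_1}<1$ for a regular $\gamma_1$. Take $k$ and $\varepsilon$ from Lemma \ref{boost} with $K=2/(\gamma_1-\alpha)$, $v=c(1-c_{\gamma_1})/4$ and $I=[\alpha,\beta]$. Choose a finite set $A$ with $\sigma_\alpha(A)^2\ge1-\varepsilon/4$. Let $E_j$ be the event that $A\times\{0\}\to A\times\{t_j\}$ inside a finite set $\Lambda_j$. By \eqref{jumps}, we can choose $\Lambda_j$ so that this restriction costs probability at most $1/j$, uniformly over $I$.

The integral of $\frac{d}{d\gamma}\P_\gamma(E_j)$ over $(\alpha,\gamma_1)$ is at most $1$. By Fatou's lemma there is a regular $\gamma<\gamma_1$ at which the derivative is at most $K$ for infinitely many $j$. Work at this $\gamma$ and along these $j$. The probability of $E_j$ tends to $c_\gamma\sigma_\gamma(A)^2\in[c/2,c_{\gamma_1}]$. So for large $j$, Lemma \ref{boost} gives an event $U_j$, determined by at most $k$ slabs, with $|\Cov(\ind_{E_j},\ind_{U_j})|\ge\varepsilon$.

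We next check that $E_j$ is nearly invariant under time shifts. Write $E_j^s$ and $U_j^s$ for the translates of these events by a fixed integer time $s\ge1$. If $A'$ is a large finite set then, up to an event of arbitrarily small probability, $E_j\cup E^s_j$ implies that $A'\times\{s\}\to A'\times\{t_j\}$. Hence $\limsup_j\P(E_j\cup E^s_j)\le c_\gamma$, and
\[\limsup_j\P(E_j\mathbin{\triangle}E^s_j)\le2c_\gamma(1-\sigma_\gamma(A)^2)\le\varepsilon/2.\]
By stationarity, $\Cov(\ind_{E^s_j},\ind_{U^s_j})$ does not depend on $s$. So for each fixed $J$,
\[\liminf_j\Big|\Cov\Big(\ind_{E_j},\frac1J\sum_{s=1}^J\ind_{U^s_j}\Big)\Big|\ge\varepsilon/2.\]
But each $U^s_j$ is independent of all but at most $k^2$ of the translates, so the average has variance at most $k^2/J$. For large $J$ this is a contradiction.
\end{proof}

\begin{remark}
If $G$ is non-amenable and unimodular, then Lemma \ref{gap} gives $c_\gamma=1$ at once, and Lemma \ref{boost} is not needed.
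\end{remark}

\subsection{Cells}
To prove Proposition \ref{alltimes} we build finite sets on which the infection persists for longer and longer times. Each consists of three copies of the previous one. The copies must be close enough to reinfect one another, yet far enough apart to fail almost independently. We arrange both by a suitable choice of metric.

Let $\Sigma(\beta,T,k)$ be the graph on $V$ in which $x$ and $y$ are joined if $p^\beta_t(x,y)\ge1/(2k^2)$ for some $t\le2T$. It is invariant under the automorphisms of $G$, is increasing in all three parameters, and is locally finite by \eqref{jumps}. It contains $G$ whenever $\beta\ge\beta_*$, $T\ge1$ and $k$ is large.

A \emph{$(\beta,T,k,c)$-cell} is a finite set $S$, together with a non-empty increasing family $\cA$ of subsets of $V$ that depends only on the vertices in $S$, such that for all $A\in\cA$ and $t\in[T,2T]$:
\begin{enumerate}
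\item[(C1)] $\P_\beta(\xi^A_t\in\cA)\ge1-k^{-20}$;
\item[(C2)] $\P_\beta(\xi^o_t\in\cA)\ge c$ and $\P_\beta(o\in\xi^A_t)\ge c$;
\item[(C3)] $|S|\le k^{21}$, and $S$ lies within distance $k$ of $o$ in $\Sigma(\beta,T,k)$.
\end{enumerate}

\begin{lemma}\label{step}
There is $k_0$ such that the following holds whenever $k\ge k_0$, $\beta\ge\beta_*$, $T\ge1$ and $c\ge1/k$. If there is a $(\beta,T,k,c)$-cell, then there is a
\[\big(\beta+k^{-1/2},\ 2k^8T,\ 9k,\ (1-1/k)c\big)\text{-cell}.\]
\end{lemma}

\begin{proof}
Put $\beta'=\beta+k^{-1/2}$, and let $D$ be the graph distance in $\Sigma(\beta',T,k)$. Say that $x$ is \emph{alive} at time $t$ if $\phi_x^{-1}(\xi_t)\in\cA$. Probabilities are at $\beta'$ unless we say otherwise.

Any $t\ge T$ can be split into at most $t/T$ pieces with lengths in $[T,2T]$. So by (C1), if $x$ is alive initially then
\begin{equation}\label{stay}
\P(x\text{ is not alive at time }t)\le(t/T)k^{-20}\qquad(t\ge T).
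\end{equation}

Suppose that $x$ is alive and that $D(x,y)=1$, with $p_s(x,y)\ge1/(2k^2)$ and $s\le2T$. The infection may occupy $x$ after time $2T-s/2$, travel to $y$ in time $s$, and make $y$ alive after a further time $2T-s/2$. By (C2), $y$ is therefore alive at time $4T$ with probability at least $c^2/(2k^2)\ge k^{-5}$.

Now suppose that $x$ is alive and $D(x,y)\le8k$. We claim that
\begin{equation}\label{spread}
\P(y\text{ is not alive at time }t)\le5k^{-12}\qquad(k^8T\le t\le4k^8T).
\end{equation}
Let $Z_n$ be the $D$-distance from $y$ to the nearest vertex that is alive at time $4nT$. While it is positive and finite, $Z_n$ decreases at each step with conditional probability at least $k^{-5}$. Consider $8k$ consecutive stretches of $k^6$ steps; together they take time $32k^7T\le t-T$. The probability that $Z_n$ keeps a constant, positive, finite value throughout some stretch is at most $8ke^{-k}$. By \eqref{stay}, the probability that $Z_n$ increases during the stretches, or that $y$ is alive at their end but not at time $t$, is at most $4k^{-12}$. If none of these events occurs then $y$ is alive at time $t$. This proves \eqref{spread}.

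Since $\Sigma(\beta',T,k)$ is infinite, connected and locally finite, it contains a geodesic of length $8k$ from $o$. Let $x_1=o$, $x_2$ and $x_3$ be its start, midpoint and end, and put $S_i=\phi_{x_i}(S)$. By (C3), these sets are at $D$-distance at least $2k$ from each other. A $k$-chain at $\beta'$ of duration at most $2T$ covers $D$-distance less than $2k$. So Lemma \ref{bottle} gives
\begin{equation}\label{far}
p^\beta_s(S_i,S_j)\le k^{42}e^{-\sqrt k/2}\qquad(i\ne j,\ s\le2T).
\end{equation}

We next claim that if $i\ne j$ and both $x_i$ and $x_j$ are alive initially, then
\begin{equation}\label{both}
\P(\text{neither is alive at time }t)\le5k^{-24}\qquad(k^8T\le t\le2k^8T).
\end{equation}
By monotonicity we may prove this at $\beta$. Split $[0,t]$ into at most $2k^8$ pieces with lengths in $[T,2T]$. Consider the process in which all infection outside $S_i$ is discarded at every endpoint of a piece, including time $0$. Let $U_i$ be the event that $x_i$ is alive at time $t$ in this process. Then $U_i$ is increasing, and $\P_\beta(U_i^c)\le2k^{-12}$ by (C1).

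The event $U_i$ is witnessed by open paths that each cross one piece from $S_i$ to $S_i$. If such a path meets one of the paths witnessing $U_j$, then some piece is crossed from $S_i$ to $S_j$. The BK inequality and \eqref{far} therefore give
\[\Cov_\beta(\ind_{U_i^c},\ind_{U_j^c})=\Cov_\beta(\ind_{U_i},\ind_{U_j})\le2k^{50}e^{-\sqrt k/2},\]
and \eqref{both} follows for large $k$.

We now define the new cell. Let $S'=S_1\cup S_2\cup S_3$, and let $\cA'$ consist of the sets for which at least two of $x_1,x_2,x_3$ are alive. Property (C3) is immediate. Let $2k^8T\le t\le4k^8T$.

For (C1), start from a set in $\cA'$, and let $n_1$ and $n_2$ count the vertices among $x_1,x_2,x_3$ that are alive at times $t/2$ and $t$. If $n_2\le1$, then one of the events
\[\{n_1=0\},\qquad\{1\le n_1\le2,\ n_2<3\},\qquad\{n_1=3,\ n_2\le1\}\]
occurs. By \eqref{spread} and \eqref{both}, their probabilities are at most $5k^{-24}$, $(15k^{-12})^2$ and $15k^{-24}$. The sum is less than $(9k)^{-20}$ for large $k$.

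For the first part of (C2), use the old (C2) for time $T$ and then \eqref{spread} for time $t-T$. For the second part, use them in the opposite order. In both cases the probability is at least $(1-15k^{-12})c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alltimes}]
Choose $\beta_*<\alpha_0<\alpha<\beta_0<\beta$, and put $h=\alpha-\alpha_0$. By Corollary \ref{three}(b) and \eqref{speed}, there are $a>0$ and $t_j\to\infty$ such that $p^\alpha_t(o,o)\ge a$ for all $t\in[t_j,e^ht_j]$. Fix an integer $n$ with $ne^h\ge n+1$. Every time in $[nt_j,2nt_j]$ is a sum of at most $2n$ times in $[t_j,e^ht_j]$, so $p^\alpha_t(o,o)\ge a^{2n}$ there. Hence the conclusion of Proposition \ref{zeroone} holds at $\beta_0$, uniformly over $t\in[nt_j,2nt_j]$.

Write $\sigma=\sigma_\alpha(\{o\})$ and take $k$ large. Let $S$ consist of $N=k^{21}$ points that are far enough apart for \eqref{var} to hold at $\alpha$, and let $\cA=\{A:|A\cap S|\ge\sigma N/2\}$. Then
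\[\nu_\alpha(\cA)\ge1-\frac4{\sigma^2N},\qquad\sigma_\alpha(A\cap S)\ge1-\frac2{\sigma^3N}\quad\text{for all }A\in\cA.\]
Let $T=nt_j$ with $j$ large. Proposition \ref{zeroone} gives (C1) and (C2) at $\beta_0$, with $c=\sigma/2$. It also gives $p^{\beta_0}_T(o,x)\ge\sigma^2/2$ for every $x\in S$, which implies (C3). So we have a $(\beta_0,T,k,\sigma/2)$-cell.

Applying Lemma \ref{step} repeatedly, we obtain $(\beta_i,T_i,k_i,c_i)$-cells with $k_i=9^ik$ and $T_{i+1}=2k_i^8T_i$. If $k$ was large enough, then $\beta_i\le\beta$ and $c_i\ge\sigma/4$ for all $i$. For $3T_i\le t\le3T_{i+1}$, use (C2) during the first and last $T_i$ units of time, and (C1) in between. This gives
\[p^\beta_t(o,o)\ge c_i^2(1-6k_i^{-12})\ge\sigma^2/32.\qedhere\]
\end{proof}

\section{Some open problems}

Lemma \ref{collide} shows that at $\lambda_2$ two independent processes eventually stop colliding, but it does not bound the expected collision time. By \eqref{dual}, such a bound is equivalent to a positive answer to the following question.

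\medskip
\noindent\textbf{Open problem.} On a non-amenable transitive graph, is $\int_0^\infty p_t(o,o)\,dt$ always finite at $\lambda_2$?
\medskip

Unimodularity was needed only to prove Lemma \ref{collide}, and below $\lambda_2$ that lemma follows directly from Proposition \ref{norm}. So the proof of Theorem \ref{ends} works for $\lambda<\lambda_2$ without unimodularity. A positive answer to the problem would settle the one remaining case.

\begin{conjecture}
On every non-unimodular transitive graph, the trace of the contact process at $\lambda_2$ has infinitely many ends almost surely on survival.
\end{conjecture}

\section{Appendix on oriented percolation and sharp thresholds}\label{appendix}

\subsection{A discrete approximation}
Fix a finite set $\Lambda\subset V$, a bounded time interval, and a small time step $\Delta$. Join $(x,i\Delta)$ to $(x,(i+1)\Delta)$ by a \emph{vertical} edge, and to $(y,(i+1)\Delta)$ by a \emph{diagonal} edge for each neighbour $y\in\Lambda$. Each edge $f$ is directed forward in time, from its tail $f^-$ to its head $f^+$. It is open independently with probability $\pi_f$, where the odds $\pi_f/(1-\pi_f)$ equal $e^\beta/\Delta$ for vertical edges and $e^\beta\Delta$ for diagonal edges. Write $\tau(u,v)$ for the probability of an open path from $u$ to $v$.

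We can couple the closed vertical edges with the marks, and the open diagonal edges with the arrows, so that with probability $1-O(\Delta)$ they correspond exactly and no time step contains more than one of them. Hence connection probabilities converge as $\Delta\to0$, uniformly in the endpoints, to those for open paths inside $\Lambda$. This holds with or without a bound on the number of jumps. The limits increase to the unrestricted probabilities as $\Lambda\uparrow V$. The same approximation gives the form of the BK inequality \citep{BK} used in Lemma \ref{step}.

Cutting a connection at its pivotal edges, and applying the BK inequality between them, goes back to \citet{Men} and \citet{AB}. Here we explore from both ends of the connection, so that only point-to-point probabilities appear.

\begin{proof}[Proof of Lemma \ref{bottle}]
For small $\Delta$ the discrete model has no $k$-chain at $\beta$ from $a$ to $b$, where consecutive pairs are now joined by an edge. Otherwise a subsequential limit of such chains would be a $k$-chain in continuous time. There is then no discrete $k$-chain at any $\gamma\le\beta$, and it suffices to show that
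\begin{equation}\label{russo}
\frac{d}{d\gamma}\tau(a,b)\ge\frac k2\,\tau(a,b)\qquad\text{for all }\gamma\le\beta.
\end{equation}

Give the edges independent \emph{capacities} $c_f\in\{0,1,2\}$ with $\P(c_f\ge i)=\pi_f^i$ for $i=1,2$, an edge being open if $c_f\ge1$. When $a\to b$, a \emph{bottleneck} is an edge of capacity $1$ that lies on every open path from $a$ to $b$. Let $N$ be the number of bottlenecks. Since $d\pi_f/d\gamma=\pi_f(1-\pi_f)=\P(c_f=1)$, Russo's formula says that the derivative in \eqref{russo} is $\E[N;a\to b]$.

Write $u\Rightarrow v$ if there are two paths from $u$ to $v$ that together use each edge $f$ at most $c_f$ times. By the max-flow min-cut theorem, this holds if $u\to v$ with no bottleneck. In any subgraph we have
\begin{equation}\label{double}
\P(u\Rightarrow v)\le\P(u\to v)^2.
\end{equation}
To see this, follow \citet{BK} and replace the edges one at a time by two independent copies, one for each path. Condition on all edges except the edge $f$ being replaced, and suppose that $f$ matters. If it is enough for one path to use $f$, then the event has probability $\pi_f$ before the replacement and at least $\pi_f$ after it. If both paths must use $f$, then the probability is $\pi_f^2$ in both cases. This proves \eqref{double}.

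Attach an edge from a new vertex $a'$ to $a$, and an edge from $b$ to a new vertex $b'$, both of capacity $1$. We count these as two further bottlenecks, not included in $N$. Let $H=H_{i,j}(f,g)$ be the event that $a\to b$, that $f$ and $g$ are bottlenecks with $f$ before $g$, and that there are exactly $i$ bottlenecks before $f$ and $j$ after $g$. We claim that
\begin{equation}\label{sausage}
\P(H,\text{ there is no bottleneck between $f$ and $g$})\le\tau(f^+,g^-)\,\P(H).
\end{equation}

Let $X$ be the set of vertices that can be reached from $a'$ without using $f$, and let $Y$ be the set from which $b'$ can be reached without using $g$. Condition on $X$, on $Y$, and on the capacities of all edges with tail in $X$ or head in $Y$. The other edges keep their original law. Consider an outcome of this conditioning that is compatible with $H$. Then
\[f^-\in X,\quad g^+\in Y,\quad c_f=c_g=1,\quad g^-,b'\notin X,\quad f^+,a'\notin Y.\]
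A path from $f^+$ to $g^-$ uses neither $f$ nor $g$, so if it is open it must avoid $X\cup Y$. The bottlenecks from $a'$ to $f^-$, and those from $g^+$ to $b'$, are already determined. Thus $H$ occurs if and only if $f^+\to g^-$ outside $X\cup Y$. If there is also no bottleneck between $f$ and $g$, then $f^+\Rightarrow g^-$ outside $X\cup Y$. Now \eqref{double} gives \eqref{sausage}.

Suppose that $a\to b$ and $N<k$. As there is no $k$-chain, some two consecutive bottlenecks $f,g$ have $\tau(f^+,g^-)<1/(2k^2)$. Their indices satisfy $i+j=N<k$. For fixed $i$ and $j$ the events $H_{i,j}(f,g)$ are disjoint, and there are at most $k^2$ choices of $(i,j)$. Summing \eqref{sausage} gives $\P(a\to b,\,N<k)\le\tau(a,b)/2$, which implies \eqref{russo}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{detour}]
Work in the discrete model, with $a=(x,0)$ and $b=(y,T)$. Let $I$ be the set of points $z$ at time $s$ such that $a\to z\to b$. Let $E$ be the event that some open path from $a$ to $b$ has at most $m+n$ jumps. Then $(q_{s,m}q_{t,n})(x,y)\le\E[|I|;E]$.

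List the paths from $a$ to $b$ with at most $m+n$ jumps in a fixed order, and condition on the first open one being $\Gamma$. The edges outside $\Gamma$ are then conditioned on a decreasing event. By Harris's inequality, they are dominated by their original law.

Each $z\in I$ that is not on $\Gamma$ lies on an open path that leaves $\Gamma$ by an edge $f$, returns to it by an edge $g$, and uses no edge of $\Gamma$. So the conditional mean of $|I|$ is at most
\[1+\sum_{f,g}\pi_f\pi_g\sum_z\tau(f^+,z)\tau(z,g^-).\]
The inner sum is at most $M(T)+o(1)$ as $\Delta\to0$. The edges leaving $\Gamma$ comprise one vertical edge for each jump and at most $d$ diagonal edges for each time step. Thus $\sum_f\pi_f\le m+n+de^\beta T$, and likewise for $g$. Letting $\Delta\to0$ and then $\Lambda\uparrow V$ proves the lemma.
\end{proof}

\subsection{Sharp thresholds}
We use the following theorem from Bourgain's appendix to \citet{Fri}; see \citet[Section 10.5]{OD}. We write $\Var_i$ for the variance in the $i$th coordinate with the others held fixed.

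\begin{theorem}[Bourgain]\label{bourgain}
For all $K,v>0$ there are $k$ and $\delta>0$ with the following property. Let $E$ be an event determined by finitely many independent, identically distributed variables $w_i$. Suppose that $\Var\ind_E\ge v$ and $\sum_i\E\Var_i\ind_E\le K$. Then, with probability at least $\delta$, there is a set $\mathcal T$ of at most $k$ indices such that $|\P(E\mid w_i,\,i\in\mathcal T)-\P(E)|\ge\delta$.
\end{theorem}

This is usually stated for a finite alphabet and one value of $v$. The constants do not depend on the alphabet, so general variables are handled by approximation. Other values of $v$ are handled by taking a union or intersection of independent copies of $E$.

The values of the variables $w_i$ that the theorem provides may be very unlikely. We must replace them by an event whose probability is bounded below. A similar difficulty with continuous time arises in \citet{vdB}.

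\begin{proof}[Proof of Lemma \ref{boost}]
For $x\in\Lambda$ and $0\le i<t$, the \emph{block} $(x,i)$ consists of the marks at $x$ and the arrows out of $x$ during $(i,i+1)$. The blocks are independent and identically distributed. Let $\mu$ be the intensity measure of the marks and arrows. The Poincar\'e inequality and Russo's formula for Poisson processes \citep[Chapters 18 and 19]{LaP} give
\[\sum_{(x,i)}\E\Var_{(x,i)}\ind_E\le\int\P(\text{adding the point $z$ changes }\ind_E)\,\mu(dz)=\frac{d}{d\gamma}\P_\gamma(E)\le K.\]
By Theorem \ref{bourgain} there are a set $\mathcal T$ of at most $k$ blocks, and a configuration $w$ on them, such that $|\P(E\mid w)-\P(E)|\ge\delta$.

Divide each unit time interval into $m$ equal parts. Let $U^+$ be the event that the blocks of $\mathcal T$ have no marks, and have an arrow along every outgoing edge in every part. Let $U^-$ be the event that they have no arrows, and have a mark in every part. We will show that for some $m$ depending only on $k$, $\delta$, $d$ and $I$,
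\begin{equation}\label{sandwich}
\P(E\mid U^-)-\delta/2\le\P(E\mid w)\le\P(E\mid U^+)+\delta/2.
\end{equation}
Then $|\Cov(\ind_E,\ind_U)|\ge\delta\,\P(U)/2$ for $U=U^+$ or $U=U^-$. The probabilities of both events are bounded below in terms of $k$, $m$, $d$ and $I$, so the lemma follows.

Consider a slab for which $W=\{x:(x,i)\in\mathcal T\}$ is non-empty, and let $\overline W$ consist of $W$ and its neighbours. Call a time \emph{relevant} if it is $i$ or $i+1$, or if it carries a mark or arrow from outside $\mathcal T$ that involves a vertex of $\overline W$. Choose $m$ so that, with probability at least $1-\delta/2$, the relevant times in every such slab are more than $(k+1)/m$ apart. Fix a configuration outside $\mathcal T$ with this property.

Suppose that $E$ occurs with $w$. Between consecutive relevant times, an open path that visits $\overline W$ stays in $\overline W$ and uses only arrows of $w$. After erasing loops it makes at most $k$ jumps there. The interval contains $k$ whole parts, so the same jumps can be made in any configuration from $U^+$, and no mark is in the way. Hence $E$ also occurs on $U^+$.

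On $U^-$, a path that enters $W$ during the slab does so at a relevant time. It cannot leave, and it meets a mark before time $i+1$. So any path that witnesses $E$ avoids the blocks of $\mathcal T$, and is also open with $w$. This proves \eqref{sandwich}.
\end{proof}

\end{document}
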